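\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\dd}{\mathrm d}
\newcommand{\ind}{\mathbf 1}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\oQ}{\overline{\mathbf Q}}
\newcommand{\bz}{\mathbf z}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sZ}{\mathscr Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\sa}{\mathsf a}
\newcommand{\sT}{\mathsf T}
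\newcommand{\gep}{\varepsilon}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\title{The continuum directed polymer in critical stable noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In dimension $d\ge3$, the continuum directed polymer in $\alpha$-stable noise exists only for $\alpha<\alpha_c=1+2/d$. We construct its counterpart at the marginal exponent, which answers a question of Berger and Lacoin. Remove the jumps smaller than $a$ from the $\alpha_c$-stable noise. We identify a critical window for the disorder intensity, located at $\beta\asymp(\log 1/a)^{-2d/(d+2)}$ and of relative width $1/\log(1/a)$, in which the partition functions and the polymer measure converge in law as $a\to0$. The limit is random, almost surely positive and scale covariant. It is also the limit of the $\alpha$-stable polymers as $\alpha\uparrow\alpha_c$. It can be seen as an analogue in dimension $d\ge3$ of the critical two-dimensional stochastic heat flow. The proof is a renormalization argument for the quenched free energy.
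\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper constructs a continuum directed polymer at the point where the construction of Berger and Lacoin \cite{BL} breaks down: stable noise of index $1+2/d$ in dimension $d\ge 3$. We obtain it through two different approximations, which we show to have the same limit. We first recall the background and describe the mechanism behind the result.

\subsection{Directed polymers in stable noise}
The continuum polymer is a Brownian motion reweighted by a space-time white noise. For Gaussian noise it was defined in dimension one in \cite{AKQ}. For one-sided $\alpha$-stable noise, $\alpha\in(1,2)$, it was defined in \cite{BL} by removing the jumps smaller than $a$ and letting $a\to0$. When $d\ge3$, the partition function has a positive limit if $\alpha<\alpha_c=1+2/d$, and tends to zero for every disorder intensity $\beta>0$ if $\alpha\ge\alpha_c$. For $\alpha<\alpha_c$ the model is the scaling limit of heavy-tailed lattice polymers \cite{BLd}, and a general theory of this subcritical regime is developed in \cite{Go}. For a general L\'evy measure $\lambda$, Berger, Chong and Lacoin \cite{BCL} proved that the condition $\int_{(0,1)} w^{\alpha_c}|\log w|\lambda(\dd w)<\infty$ on small jumps is sufficient for non-degeneracy, and necessary up to iterated logarithms.

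\subsection{Marginal disorder}
At $\alpha=\alpha_c$ the model is formally invariant under diffusive scaling. Berger and Lacoin \cite[\S2.5.4(c)]{BL} asked whether a non-trivial limit in law appears if $\beta$ tends to zero with $a$, and suggested that $\beta$ should be a negative power of $\log(1/a)$.

For disorder with finite variance the marginal dimension is $d=2$. There, Caravenna, Sun and Zygouras found a phase transition on a logarithmic scale \cite{CSZ17}, and then proved that the partition functions have a unique limit in the critical window, the stochastic heat flow \cite{CSZ23}; see also \cite{Ts}. These works rely on second and higher moments, which in particular locate the critical point. Such moments are infinite here.

The exponent $1+2/d$ also appears at the transition from weak to strong disorder of lattice polymers in dimension $d\ge3$ \cite{JL}. That transition is of infinite order \cite{La}, and McCulloch and Nahum \cite{MN} observed heuristically that such behavior can come from a renormalization of the tail of the disorder.

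\subsection{An informal description of the renormalization}
Consider two large atoms of the noise, with weights $w,w'$, separated by a short time $t$ and by $x$ in space. From afar they act as one atom of weight $ww'\rho_t(x)$, where $\rho_t$ is the heat kernel. We forbid the path to collect two atoms less than $\tau$ apart in time, and compensate by adding these composite atoms to the L\'evy measure. Put $\ell\approx\frac d2\log\tau$, and write the resulting L\'evy measure as a multiple of $G(\ell,\log w-\ell)\,w^{-1-\alpha_c}\dd w$. We prove that the free energy is almost independent of $\ell$ when
\begin{equation}\label{informal}
\partial_\ell G(y)=\partial_yG(y)+\int_0^yG(u)G(y-u)\,\dd u+\gamma\, G(0)G(y),
\end{equation}
for an explicit constant $\gamma$. Without its last term, this is the equation that Derrida and Retaux \cite{DR} obtained in a toy model of depinning; see also \cite{HMP}. The critical window is the range of $\beta$ for which the solution becomes of order one at the macroscopic scale $\ell=0$. Near that scale, the solutions coming from our two approximations approach one and the same trajectory.

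The main difficulty is the precision required. At distance $r=-\ell$ from the macroscopic scale, $G$ has size $r^{-2}$, the leading terms of \eqref{informal} have size $r^{-3}$, and the last term has size $r^{-4}$. To identify the limit, all errors must be smaller than $r^{-4}$ by a power of $r$.

\section{Model and results}

Throughout, $d\ge3$ and $p:=\alpha_c=1+\frac2d\le\frac53$. We let $\bQ$ be the law of a standard Brownian motion $B$ in $\R^d$ started at the origin.

\subsection{The critical window and the scaling limit}
Let $\lambda$ be a finite measure on $(0,\infty)$ with $\kappa:=\int w\,\lambda(\dd w)<\infty$. Let $\omega$ be a Poisson process of \emph{atoms} $(z,w)$, $z=(t,x)\in(0,\infty)\times\R^d$, with intensity $\dd z\,\lambda(\dd w)$, and let $\xi=\sum_{(z,w)\in\omega}w\delta_z-\kappa\,\dd z$. For $0\le s<t$ and $f\in L^1(\bQ)$ set
\begin{equation}\label{chaos}
\cZ_{s,t}(f):=\bQ(f)+\sum_{k\ge1}\int_{s<t_1<\dots<t_k<t}\varrho(\bz,f)\prod_{i=1}^k\xi(\dd z_i),
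\end{equation}
where $z_i=(t_i,x_i)$ and $\varrho(\bz,f)$ is the density at $(x_1,\dots,x_k)$ of $(B_{t_1},\dots,B_{t_k})$ under $f\bQ$. This defines a positive random measure with mean $\bQ$ (see \cite[\S3]{BL}). In the theorems we regard $\cZ_{s,t}$ as a measure on $C([s,t],\R^d)$. The polymer measure is $\cZ_{0,T}(\cdot)/\cZ_{0,T}(1)$.

The $\alpha$-stable noise with intensity $\beta$, truncated at $a>0$, corresponds to
\[
\lambda(\dd w)=\alpha\beta^\alpha w^{-1-\alpha}\ind_{\{w\ge\beta a\}}\dd w .
\]
For $1<\alpha<p$, the variable $\cZ_{s,t}(f)$ converges in $L^1$ as $a\to0$ \cite[Thm.~2.1 and Cor.~4.2]{BL}, and we refer to the limit as the case $a=0$. Our noise is fully centered, so our partition functions differ from those of \cite{BL} by the factor $e^{\alpha\beta (t-s)/(\alpha-1)}$, which tends to $1$ below.

Let $\mu=1.8751\ldots$ be the smallest positive root of $\cos\mu\cosh\mu=-1$, and set
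\[
c_d:=\pi d\,p^{\frac d2-1},\qquad \gamma:=2\Big(\Gamma'(1)-\frac{\Gamma'(-p)}{\Gamma(-p)}\Big).
\]
Two constants $\theta_1,\theta_2$, which depend only on $d$, are fixed in Section~\ref{sec:seq}. Given $\theta\in\R$, we call a sequence of parameters $(\alpha_n,\beta_n,a_n)$ \emph{$\theta$-critical} in either of the following cases.

\smallskip\noindent
\textbf{(I)} $\alpha=p$, $L:=\log(1/a)\to\infty$, and
\begin{equation}\label{winI}
\beta^{p}=\frac{c_d\,\mu^2}{\big(L+(\frac2p+\frac{2\gamma}3)\log L-\theta-\theta_1+o(1)\big)^2}.
\end{equation}
\textbf{(II)} $a=0$, $\delta:=p-\alpha\downarrow0$, and
\begin{equation}\label{winII}
\beta^{\alpha}=2c_d\,\delta^2\exp\Big(\delta\big(\tfrac{2\gamma}3\log\delta+\theta+\theta_2+o(1)\big)\Big).
\end{equation}
We write $\cZ^n$ for the corresponding partition functions. Spaces of finite measures carry the weak topology.

\begin{theorem}\label{thm:main}
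For every $\theta\in\R$ there is a family of random measures $\sZ^\theta=(\sZ^\theta_{s,t})_{0\le s<t}$ such that, along every $\theta$-critical sequence, $(\cZ^n_{s,t})_{0\le s<t}$ converges to $\sZ^\theta$ in the sense of finite-dimensional distributions. For every $T>0$ we have $\sZ^\theta_{0,T}(1)>0$ almost surely. Consequently the polymer measures converge in law to
\[
\bQ^\theta_T:=\sZ^\theta_{0,T}(\cdot)/\sZ^\theta_{0,T}(1).
\]
\end{theorem}

\subsection{Main properties of the critical polymer}
Let $(\mathsf D_cB)_t=c^{-1}B_{c^2t}$.

\begin{theorem}\label{thm:prop}
For every $\theta\in\R$ and $T>0$ the following hold.
\begin{itemize}
\item[(i)] $\E[\sZ^\theta_{s,t}(f)]=\bQ(f)$, and the measures attached to disjoint time intervals are independent.
\item[(ii)] Neither $\sZ^\theta_{0,T}(1)$ nor $\bQ^\theta_T$ is deterministic.
\item[(iii)] For $c>0$, the family $\sZ^\theta_{c^2s,c^2t}(f\circ\mathsf D_c)$ has the law of $\sZ^{\theta+d\log c}_{s,t}(f)$.
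\item[(iv)] $\E|\sZ^\theta_{0,T}(1)-1|\to0$ as $\theta\to-\infty$, and distinct values of $\theta$ give distinct laws for $\sZ^\theta$.
\end{itemize}
\end{theorem}

\subsection{Further discussion on the results}
Case (I) confirms the prediction of \cite{BL}, with $\beta\sim(c_d\mu^2)^{1/p}(\log 1/a)^{-2d/(d+2)}$. Case (II) characterizes the limit without any truncation, as the boundary point of the family of stable polymers.

For $s>0$, the choice $f=h(B_s,B_t)/\rho_s(B_s)$ with $h\in C_c(\R^{2d})$ shows that Theorem~\ref{thm:main} contains the convergence of the fundamental solutions of $\partial_tu=\frac12\Delta u+u\xi$, as random measures in both space variables. This is the form of convergence proved in \cite{CSZ23}. In contrast with dimension two, the partition function started from a single point stays positive in the limit.

We expect $\sZ^\theta$ to describe also near-critical lattice polymers, and polymers in a fixed L\'evy noise at weak coupling. We do not prove this.

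\subsection{Organisation of the rest of the paper}
Section~\ref{sec:prelim} introduces the time cutoff and differentiates the free energy with respect to it. Section~\ref{sec:pair} contains the main estimate on this derivative. Section~\ref{sec:comp} turns it into a comparison principle for \eqref{informal}, which Section~\ref{sec:seq} applies to the two kinds of critical sequences. The theorems are proved in Section~\ref{sec:proof}. The appendix treats a system of ordinary differential equations.

\section{Preliminaries: the model with a time cutoff}\label{sec:prelim}

We use the Mecke equation and the differentiation formula in the intensity of a Poisson process; see \cite[Chapters 4 and 19]{LP}. We set
\[
\psi(x):=x-\log(1+x),\qquad \psi'(x)=x/(1+x).
\]
On $\R_+$ the function $\psi'$ is concave and subadditive, $x\psi'(x)\le2\psi(x)$, and $v\psi(x)\le\psi(vx)\le v^2\psi(x)$ for $v\ge1$.

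\subsection{Test functions and free energy}
It is convenient to average over the times at which the noise is switched on and off. Let $\oQ=\dd s\,\dd t\,\bQ(\dd B)$ on the triples $(s,t,B)$ with $s\in\R$ and $t>s\vee0$. For $\tau\ge0$, let $\cZ^\tau_{s,t}$ be the series \eqref{chaos} restricted to chains with $t_i-t_{i-1}\ge\tau$ for all $i\ge1$, where $t_0:=0$. We always assume $\kappa\tau\le1/10$. For a non-negative $\phi\in L^1(\oQ)$ put
\[
Z=Z(\phi):=\iint\cZ^\tau_{s\vee0,t}\big(\phi(s,t,\cdot)\big)\,\dd s\,\dd t,\qquad \cF=\cF(\tau,\lambda,\phi):=\E\log(1+Z).
\]
We check below that $Z$ is a positive functional. Since $\E Z=\oQ(\phi)$, it follows that
\begin{equation}\label{lip}
|\cF(\phi)-\cF(\phi')|\le\E|Z(\phi)-Z(\phi')|\le\|\phi-\phi'\|_1 .
\end{equation}
A \emph{test function} is a function of the form
\[
\phi=K\exp\big(-|s|-t+V(s,t,J_1,\dots,J_j)\big),\qquad J_i=\int_0^\infty\varphi_i(u,B_u)\,\dd u,
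\]
with $K\in(0,1]$, $V\in C_b^2$ and $\varphi_i\in C_c^\infty(\R^{1+d})$. Test functions are dense in $L^1_+(\oQ)$. Until Section~\ref{sec:proof}, $\phi$ is a test function. Constants may depend on $d$, $V$ and the $\varphi_i$, but never on $K$.

\subsection{The partition function as a sum}
For a bounded Borel set $U\subset\R$ let
\[
\Xi(U):=\sum_{k\ge0}\frac{(-\kappa)^k}{k!}\big|\{u\in U^k:\ |u_i-u_j|\ge\tau\text{ for }i\neq j\}\big| .
\]
The next lemma is the classical bound for a hard-core gas at small negative activity; see \cite{SS}.

\begin{lemma}\label{lem:gas}
If $U'\subset U$, then $0<e^{-2\kappa|U\setminus U'|}\,\Xi(U')\le\Xi(U)\le\Xi(U')$.
\end{lemma}
\begin{proof}
With $U_v=U'\cup(U\cap(-\infty,v])$ we have $\partial_v\Xi(U_v)=-\kappa\ind_{U\setminus U'}(v)\,\Xi(U_v\setminus(v-\tau,v+\tau))$. Suppose the claim holds whenever $|U|\le x$. For such sets $\Xi(U)\ge e^{-2\kappa x}$, and the ratio $\Xi(U\setminus(v-\tau,v+\tau))/\Xi(U)$ lies in $[1,e^{4\kappa\tau}]\subset[1,\frac32]$. Now $\Xi$ is locally Lipschitz for the measure of the symmetric difference. So the ratio stays in $[0,2]$ for $|U|\le x+\eta$, where $\eta>0$ is bounded below when $x$ is bounded. Integrating in $v$ gives the claim for $|U|\le x+\eta$.
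\end{proof}

For a finite set $\bz$ of space-time points with times $t_i$, let
\[
H_{s,t}(\bz):=\Xi\Big((s\vee\tau,t)\setminus\bigcup_i(t_i-\tau,t_i+\tau)\Big)
\]
if the $t_i$ lie in $(s,t)$ and are at distance at least $\tau$ from each other and from $0$. Let $H_{s,t}(\bz):=0$ otherwise. Define
\begin{equation}\label{sum}
Z[\bz]:=\sum_{\sigma\subset\omega\text{ finite}}\ \prod_{(z,w)\in\sigma}w\iint H_{s,t}(\sigma\cup\bz)\,\varrho\big(\sigma\cup\bz,\phi(s,t,\cdot)\big)\,\dd s\,\dd t .
\end{equation}
Integrating out the Lebesgue part of $\xi$, as in \cite[\S3.2]{BL}, gives $Z=Z[\emptyset]\ge0$. In the same way, $Z[z]$ and $Z[z,z']$ are the coefficients of $\xi(\dd z)$ and $\xi(\dd z)\xi(\dd z')$ in $Z$. They are not affected by atoms at $z$ or $z'$, and adding the atom $(z,w)$ changes $Z$ into $Z+wZ[z]$.

By Lemma~\ref{lem:gas}, $H_{s,t}(\bz\cup\{z\})\le2H_{s,t}(\bz)$. Moreover, given $B$ at times that are at distance at least $\tau$ from $u$, the density of $B_u$ is at most $C\tau^{-d/2}$. Comparing \eqref{sum} term by term, and using that $V$ is bounded, we get the deterministic bounds
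\begin{equation}\label{det}
\int Z[\bz,(u,x)]\,\dd x\le2Z[\bz],\qquad Z[\bz,(u,x)]\le C\tau^{-d/2}Z[\bz].
\end{equation}
The first one holds for every $\phi\ge0$.

\subsection{Two differentiation formulas}
Set
\[
\Pi(a,b,c):=\psi(a+b+c)-\psi(a+b)-c\psi'(a)-c\psi'(b),\qquad\text{so that }|\Pi|\le2c .
\]
Given two atoms $(z,w)$ and $(z',w')$, we write in this section and the next
\[
a=\frac{wZ[z]}{1+Z},\qquad b=\frac{w'Z[z']}{1+Z},\qquad c=\frac{ww'Z[z,z']}{1+Z}.
\]

\begin{lemma}\label{lem:diff}
The derivative of $\cF$ in the direction $\dot\lambda$ is
\begin{equation}\label{dlambda}
-\int\dot\lambda(\dd w)\int\E\psi(a)\,\dd z .
\end{equation}
In particular $\cF$ is non-increasing in $\lambda$, and changes by at most $CK\int w\,|\lambda-\lambda'|(\dd w)$ when $\lambda$ is replaced by $\lambda'$. Furthermore
\begin{equation}\label{dtau}
\partial_\tau\cF=\iint\lambda(\dd w)\lambda(\dd w')\int_{t'=t+\tau}\E\,\Pi(a,b,c)\,\dd z\,\dd x'+\int\lambda(\dd w)\int_{t=\tau}\E\psi(a)\,\dd x .
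\end{equation}
\end{lemma}
\begin{proof}
An added atom increases $\log(1+Z)$ by $\log(1+a)$, and $\partial_\kappa Z=-\int Z[z]\dd z$. This gives \eqref{dlambda}.

As $\tau$ increases, $Z$ loses the chains whose shortest gap equals $\tau$. Thus $\tau\mapsto Z$ has bounded variation, with expected variation at most $CK(\kappa+\kappa^2)\dd\tau$, and
\[
-\dd Z=\iint_{t'-t\in\dd\tau}Z[z,z']\,\xi(\dd z)\xi(\dd z')+\int_{t\in\dd\tau}Z[z]\,\xi(\dd z).
\]
Split each $\xi$ into its atomic and Lebesgue parts. The purely atomic terms are jumps, and the other terms are absolutely continuous in $\tau$. By the chain rule and the Mecke equation, the double integral contributes to $\partial_\tau\cF$ the integrand
\[
\log\frac{1+a+b}{1+a+b+c}+\frac c{1+a}+\frac c{1+b}-c=\Pi(a,b,c),
\]
and the single integral contributes $-\log(1+a)+a$.
\end{proof}

Formula \eqref{dtau} is a Poisson version of Polchinski's equation \cite{Po}. The expectations in \eqref{dlambda}--\eqref{dtau}, once integrated over positions, are continuous in $w$, $w'$, $\tau$ and $\lambda$. Hence the chain rule applies when $\tau$ and $\lambda$ vary together.

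\subsection{Reduced variables}\label{sec:reduced}
Let $\alpha\in[1+\frac34(p-1),p]$ and $\delta=p-\alpha$. All estimates are uniform in $\alpha$. Note that $\alpha-1\le\frac23$ and $2-\alpha\ge\frac13$. Put
\[
\tau_\alpha:=\frac{e^{-1/\alpha}}{2\pi},\qquad\rho:=\rho_{\tau_\alpha},\qquad A_\alpha:=\Big(\frac2d\,\tau_\alpha\int\rho^\alpha\Big)^{-1},\qquad\text{so that }A_p=p\,c_d .
\]
Let $S:=\log\rho(h)$, where $h$ has density proportional to $\rho^\alpha$, and write $\bE$ for the corresponding expectation. The variable $S$ is bounded above and has an exponential lower tail. The value of $\tau_\alpha$ is chosen so that $\bE S=0$. We also set
\begin{equation}\label{gamma}
\gamma_\alpha:=2\int_0^\infty\frac{(1+x)^\alpha-1-\alpha x-x^\alpha\ind_{x\ge1}}{x^{1+\alpha}}\,\dd x=2\Big(\Gamma'(1)-\frac{\Gamma'(-\alpha)}{\Gamma(-\alpha)}\Big).
\end{equation}
The equality follows by letting $s\uparrow\alpha$ in $\int_0^\infty((1+x)^s-1-sx)x^{-1-\alpha}\dd x=\Gamma(-\alpha)\Gamma(\alpha-s)/\Gamma(-s)$.

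Let $\ell=-r$, where $r\ge r_0$ is large, and let $Y:=(\log r)^2$. A \emph{profile} $F$ at scale $\ell$ encodes the model
\[
\tau=\tau_\alpha e^{(p-1)\ell},\qquad\lambda(\dd w)=A_\alpha e^{-\delta\ell}F(\log w-\ell)\,w^{-1-\alpha}\dd w .
\]
We write $w=e^{\ell+y}$. The profile is \emph{admissible} if
\[
0\le F\le\gep\,\ind_{[y_0,3r]},\qquad\text{with }\gep\le C_0r^{-2}\text{ and }-\log r-1\le y_0\le r .
\]
From now on, constants and $r_0$ may also depend on $C_0$. For an admissible profile we have $\kappa\tau\le C\gep e^{-(\alpha-1)y_0}\le Cr^{-4/3}$.

For a random function $g(z)$ let $\av g:=e^{-p\ell}\,\E\int_{t\ge\tau}g(z)\dd z$. For $h\in\R^d$ and $v\ge\tau$ put $\bar h=e^{\ell/d}h$ and
\[
m(z):=\frac{e^\ell Z[z]}{1+Z},\qquad q_v(z,h):=\frac{e^{2\ell}Z[z,z+(v,\bar h)]}{1+Z},\qquad q:=q_\tau,\qquad m':=m(z+(\tau,\bar h)).
\]
By \eqref{det} and the convexity of $\psi$,
\begin{equation}\label{mq}
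m\le C,\qquad q_v\le Cm,\qquad\int q_v\,\dd h\le2m,\qquad\int\psi(xq_v)\,\dd h\le C\psi(xm)\quad(x\ge0).
\end{equation}
The same bounds hold for $q$ and $m'$, with the later point held fixed in the integrals. Since $\E\int Z[(t,x)]\dd x\le CKe^{-t}$, we also have
\begin{equation}\label{mass}
\av m\le CKe^{(p-1)r},\qquad\av{m\ind_{t>r}}+\av{m\ind_{t\le2\tau}}\le CK .
\end{equation}
The \emph{response} of the free energy to atoms of size $y$ is
\[
D(y):=A_\alpha e^{-\alpha y}\av{\psi(e^ym)}=A_\alpha\av{m^\alpha k(y+\log m)},\qquad k(u):=e^{-\alpha u}\psi(e^u).
\]
By \eqref{dlambda}, a variation $\dot F$ of the profile changes $\cF$ at rate $-\int\dot FD$. We have no useful a priori bound on $D$ for $y\le r$, so errors are measured in terms of
\[
M:=\int_{y_0}^\infty D(y)\,\dd y,\qquad M_0:=\int_{y_0}^\infty e^{-y/Y}D(y)\,\dd y .
\]
The following facts are direct consequences of $m\le C$ and \eqref{mass}:
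\begin{gather}
D(y)\le CKe^{-cy}\ \text{ for }y\ge2r,\label{Dlarge}\\
D(y)\asymp e^{(2-\alpha)y}\av{m^2}\quad\text{and}\quad D(y)=\tfrac12A_\alpha e^{(2-\alpha)y}\av{m^2}(1+O(e^y))\ \text{ for }y\le1,\label{Dsmall}\\
\av{m^\alpha}\le CM\quad\text{and}\quad\langle m^{\alpha+1/Y}\rangle\le CM_0\ \text{ if }y_0\le0 .\label{MM}
\end{gather}
Finally, \eqref{dtau} reads $\frac{\dd\tau}{\dd\ell}\partial_\tau\cF=\cP+\cB$, where
\begin{equation}\label{P}
\cP=\frac{A_\alpha}{\int\rho^\alpha}\iint F(y)F(y')e^{-\alpha(y+y')}\av{\int\Pi\big(e^ym,e^{y'}m',e^{y+y'}q\big)\dd h}\dd y\,\dd y' .
\end{equation}
The boundary term satisfies $0\le\cB\le CK\gep$, because $\int F(y)e^{-\alpha y}\psi(e^ym)\dd y\le C\gep m$.

\section{The effect of the cutoff}\label{sec:pair}

We now express $\cP$ in terms of $D$. Call an admissible profile \emph{regular} if $y_0=-\log r-1$ and $|F'|\le C_0\gep r^{-1/4}$ on $[-\log r,3r]$. Let $\cE:=\gep^2YM_0+Kr^{-7/2}$.

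\begin{proposition}\label{prop:pair}
For an admissible profile,
\begin{equation}\label{first}
\cP=\int_{y_0}^{2r}\bE\big[F*F(y-S)\big]D(y)\,\dd y+O\Big(\gep^2\big(r^{-1}+e^{-(\alpha-1)y_0}\big)M+\cE\Big).
\end{equation}
For a regular profile, with $N:=\int_{-\infty}^0F$,
\begin{equation}\label{second}
\cP=\int_{y_0}^{2r}\Big(\bE\big[F*F(y-S)\big]+\big(\gamma_\alpha F(0)-2N\big)F(y)\Big)D(y)\,\dd y+O\big(\gep^2r^{-1/5}M+\cE\big).
\end{equation}
\end{proposition}

The proof consists in replacing $q$ by $\rho m$. We do this in two ways: in distribution, with a very small error, and pathwise, with a larger error.

\subsection{Cutting out a time slab}

\begin{lemma}\label{lem:cut}
Let $(\Theta_h)_{h\in\R^d}$ be non-decreasing $\vartheta$-Lipschitz functions on $\R_+$, with $\Theta_h(0)=0$ and $\Theta_h(vx)\le v^2\Theta_h(x)$ for $v\ge1$. For an admissible profile,
\[
\av{\int\Theta_h(q)\,\dd h}=\big(1+O(r^{-2})\big)\av{\int\Theta_h(\rho(h)m)\,\dd h}+O\big(\vartheta r^3(M+K)\big).
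\]
\end{lemma}

\begin{proof}
By \eqref{mq} and \eqref{mass}, times larger than $r$ contribute $O(\vartheta K)$ to both sides. Fix $u\in[\tau,r]$ and $h\in\R^d$, and let $I=(u,u+\tau]$. Let $\omega^h$ be obtained from $\omega$ by deleting the atoms with time in $I$ and translating the later ones by $-(\tau,\bar h)$. It has the same law as $\omega$.

Given $(s,t,B)$, insert in $B$ at time $u$ a Brownian bridge of duration $\tau$ and increment $\bar h$, and add $\tau$ to those of $s,t$ that exceed $u$. Let $\phi^h(s,t,B)$ be the value of $\phi$ at the new triple, averaged over the bridge. By Taylor's formula,
\begin{equation}\label{phih}
\phi^h\asymp\phi,\qquad\log\phi^h=\log\phi+\bar h\cdot\Upsilon+O\big(\tau(1+|h|^2)\big),
\end{equation}
where $\Upsilon=\Upsilon(u,s,t,B)$ is bounded and does not depend on $h$. Let $Z^h$ and $m^h$ be defined from $(\omega^h,\phi^h)$, and let $X:=(1+Z^h)/(1+Z)$. Removing the slab $I$ maps the chains through $z=(u,x)$ and $z+(\tau,\bar h)$ bijectively onto the chains through $z$. Hence $Z[z,z+(\tau,\bar h)]=\rho_\tau(\bar h)Z^h[z]$, that is,
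\begin{equation}\label{qX}
q(z,h)=\rho(h)\,X\,m^h(z).
\end{equation}

\emph{Step 1: $X$ is close to $1$.} We claim that
\begin{equation}\label{gap}
\int_\tau^r\dd u\int\rho(h)\,\E\big[X-1-\log X\big]\dd h\le C\tau(M+rK).
\end{equation}
We have $\E\log X=\cF(\phi^h)-\cF(\phi)$. By \eqref{phih} and the Cauchy--Schwarz inequality, in any fixed environment,
\[
\big(1+Z(\phi^h)\big)\big(1+Z(\phi^{-h})\big)\ge\big(1+e^{-C\tau(1+|h|^2)}Z(\phi)\big)^2 .
\]
As $\rho$ is even, this gives $-\int\rho\,\E\log X\,\dd h\le C\tau K$.

Next let $Z^\circ$ be associated with $\phi\ind_{\{s,t\notin I\}}$, so that $0\le Z^\circ[\bz]\le Z[\bz]$. The average $\int\rho Z^h\dd h$ is the part of the series $Z^\circ$ made of the chains that avoid $I$ and whose gap across $I$, if there is one, is at least $2\tau$. Therefore
\[
Z\ge Z^\circ=\int\rho Z^h\dd h+\int_{t\in I}Z^\circ[z]\,\xi(\dd z)+\iint_\Delta Z^\circ[z,z']\,\xi(\dd z)\xi(\dd z'),
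\]
with $\Delta=\{t\le u,\ u+\tau<t'<t+2\tau\}$. Divide by $1+Z$ and apply the Mecke equation. Writing $a^\circ\le a$ and $c^\circ\le c$ for the quantities with $Z^\circ$ in the numerator, we obtain
\[
\int\rho\,\E[X-1]\dd h\le\int\lambda(\dd w)\int_{t\in I}\E\big[a^\circ\psi'(a)\big]+\iint\lambda(\dd w)\lambda(\dd w')\iint_\Delta\E\Big[c^\circ\big(\psi'(a+b+c)-\psi'(a)-\psi'(b)\big)\Big].
\]
The two integrands are at most $2\psi(a)$ and $2\psi(c)$. After integration in $u$, the first term is at most $2\tau\int FD$. By \eqref{mq} the second is at most $C\tau\int(F*F)D$. Both are $O(\tau M)$, using \eqref{Dsmall} if $y_0<0$. This proves \eqref{gap}.

\emph{Step 2: conclusion.} If $|X-1|\ge r^{-2}$, then $|X-1|\le Cr^2(X-1-\log X)$. So \eqref{qX} gives
\[
|\Theta_h(q)-\Theta_h(\rho m^h)|\le Cr^{-2}\Theta_h(\rho m^h)+C\vartheta r^2\rho\,m^h\,(X-1-\log X).
\]
The variable $X$ does not depend on $x$, and $\int m^h\dd x\le2e^\ell$. By \eqref{gap}, the last term therefore contributes at most $C\vartheta r^2(M+rK)$.

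Finally let $\tilde m$ be defined from $(\omega^h,\phi)$. It has the same law as $m$. By \eqref{phih}, $m^h/\tilde m$ is bounded, and equals $1+O(r^{-2})$ if $|h|\le r$. The region $|h|>r$ contributes at most $C\vartheta e^{-cr^2}\av m=O(\vartheta K)$.
\end{proof}

\subsection{Regularity of the pinned partition function}

\begin{lemma}\label{lem:smooth}
For a regular profile,
\[
\av{\int m^{\alpha-1}|q-\rho m|\,\dd h}\le C\big(r^{-1/2}M+M_0+Kr^{-1}\big),
\]
and the same bound holds with $m'$ in place of $m$.
\end{lemma}

\begin{proof}
Let $\Theta$ be the convex $C^1$ function equal to $x^\alpha$ on $[0,e^{-Y}]$ and affine afterwards. Its Lipschitz constant is smaller than any power of $1/r$. Put $n=q/\rho$ and $\Gamma_\Theta:=\Theta(n)-\Theta(m)-\Theta'(m)(n-m)\ge0$. Then
\[
\av{\int\rho\,\Gamma_\Theta\,\dd h}=\Big(\av{\int\rho\,\Theta(n)\dd h}-\av{\Theta(m)}\Big)+\av{\Theta'(m)\Big(m-\int q\,\dd h\Big)} .
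\]
The first bracket is $O(r^{-2}(M+K))$, by Lemma~\ref{lem:cut} with $\Theta_h(x)=\rho(h)\Theta(x/\rho(h))$.

For the second, fix $z=(u,x)$ and sort the terms of \eqref{sum} for $Z[z]$ into three classes.
\begin{itemize}
\item Terms with final time $t\le u+\tau$. By Lemma~\ref{lem:gas} and $\kappa r\tau\le C$, their weight varies by a bounded factor as $t$ ranges over $(u,u+r\tau]$. So they sum to at most $Cr^{-1}Z[z]$.
\item Terms with $t>u+\tau$ and no atom of $\sigma$ at a time in $[u+\tau,u+2\tau)$. Adding a point at time $u+\tau$ increases $H_{s,t}$, by Lemma~\ref{lem:gas}. So they sum to at most $\int Z[z,(u+\tau,x')]\dd x'$.
\item The other terms. They sum to $\sum wZ[z,z'']$, over the atoms $(z'',w)$ with time in $[u+\tau,u+2\tau)$.
\end{itemize}
Adding such an atom increases $Z$, and increases $m$ by at most $e^yq_v$. Since $\Theta'(x)\le\alpha x^{\alpha-1}$, the Mecke equation and \eqref{mq} bound the second term by
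\begin{multline*}
Cr^{-1}\av{m^\alpha}+C\int F(y)e^{-\alpha y}\sup_{v\ge\tau}\av{\int(m+e^yq_v)^{\alpha-1}e^yq_v\,\dd h}\dd y\\
\le C\av{m^\alpha}\Big(r^{-1}+\int F(y)\big(e^{(1-\alpha)y}+1\big)\dd y\Big)\le Cr^{-1}M .
\end{multline*}
Thus $\av{\int\rho\,\Gamma_\Theta\,\dd h}\le C(r^{-1}M+r^{-2}K)$.

Suppose $m\le e^{-Y}/2$ and let $x=|n/m-1|$. Then $\Gamma_\Theta\ge cm^\alpha\min(x,x^2)$, so that
\[
m^{\alpha-1}|n-m|\le r^{-1/2}m^\alpha+Cr^{1/2}\Gamma_\Theta .
\]
The region $m>e^{-Y}/2$ contributes $O(M_0)$, by \eqref{mq} and \eqref{MM}. This proves the bound for $m$.

For $m'$ we fix $z'=(u+\tau,x')$. We sort the terms of $Z[z']$ according to whether $s\ge u$, and whether $\sigma$ has an atom at a time in $(u-\tau,u]$. The only other change is that $z'$ ranges over times at least $2\tau$. By \eqref{mass}, this alters $\av{\Theta(m)}$ by $O(Kr^{-2})$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:pair}}

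\emph{Step 1: the leading term.} Consider first \eqref{P} with $\Pi$ replaced by $\psi(c)$, and let $W=y+y'\ge2y_0$. We have $F*F(W)\le\gep^2(W-2y_0)$. By \eqref{mq} and \eqref{Dsmall}, the range $W\le Y$ contributes $O(\gep^2YM_0)$, and this remains true with $q$ replaced by $\rho m$. For the range $W>Y$ we apply Lemma~\ref{lem:cut} to
\[
\Theta(x)=\int_Y^\infty F*F(W)\,e^{-\alpha W}\psi(e^Wx)\,\dd W,\qquad\vartheta\le C\gep^2re^{-(\alpha-1)Y}.
\]
Up to $O(\gep^2r^{-1}M+\cE)$ we may thus replace $q$ by $\rho m$. The result is exactly
\[
\int F*F(W)\,\bE D(W+S)\,\dd W=\int_\R\bE[F*F(y-S)]D(y)\,\dd y .
\]
The part $y>2r$ is $O(\cE)$ by \eqref{Dlarge}. In the part $y=W+S<y_0$, either $W\le Y$, which we have treated, or $S<-Y/2$. In the latter case $D(W+S)\le e^{(\alpha-1)|S|}D(W)$, and $\bE[e^{(\alpha-1)|S|};S<-Y/2]\le e^{-cY}$. So the integral can be restricted to $[y_0,2r]$.

By subadditivity of $\psi'$ we have $|\Pi-\psi(c)|\le c\psi'(a)+c\psi'(b)$. By \eqref{mq}, this difference contributes at most $C\int F(y')e^{(1-\alpha)y'}\dd y'\int FD$. This proves \eqref{first}.

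\emph{Step 2: decomposition of the correction.} Let $F$ be regular. Write
\[
\Pi=\psi(c)+\Lambda(a,c)+\Lambda(b,c)+R,\qquad\Lambda(a,c):=\psi(a+c)-\psi(a)-\psi(c)-c\psi'(a).
\]
Then $R$ is the third difference of $\psi$ at $0$ with steps $a,b,c$. Since $\psi'''(x)=-2(1+x)^{-3}$, we get $|R|\le2c\log(1+a)\log(1+b)$. Its contribution to $\cP$ is therefore at most
\[
C\gep^2\av{\int q\,(mm')^{\alpha-1}\dd h}\le C\gep^2\av{m^{2\alpha-1}}\le C\gep^2M_0 .
\]
A direct computation gives
\[
|\partial_c\Lambda(a,c)|\le2\psi'(a)\psi'(c),\qquad|\Lambda(a,c)|\le2\psi'(a)\psi(c).
\]
Moreover $q\vee\rho m\le Cm$, and
\[
\iint_{y'\ge y_0}e^{(1-\alpha)(y+y')}\psi'(e^ym)\psi'(e^{y+y'}m)\,\dd y\,\dd y'\le Cm^{\alpha-1}\log r .
\]
By Lemma~\ref{lem:smooth}, we may therefore replace $q$ by $\rho m$ in $\Lambda(a,c)$, and by $\rho m'$ in $\Lambda(b,c)$, within the error allowed in \eqref{second}. The two terms then agree except for the times in $[\tau,2\tau]$, which cost $O(K\gep^2\log r)$ by \eqref{mass}.

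\emph{Step 3: evaluation.} Put $\bar y=-\log m\ge-C$ and substitute $y=\bar y+u$, $y'=v-S$. Each of the two terms becomes $A_\alpha\av{m^\alpha J(\bar y)}$, where
\[
J(\bar y)=\bE\iint F(\bar y+u)F(v-S)\,e^{-\alpha(u+v)}\Lambda(e^u,e^{u+v})\,\dd u\,\dd v .
\]
The last two factors are bounded by $2\min(1,e^u)k(u+v)$. The region $\bar y>2r$ contributes $O(Ke^{-cr})$ by \eqref{mass}. For $-C\le\bar y\le2r$ and all $u\in\R$, regularity implies
\begin{equation}\label{reg}
|F(\bar y+u)-F(\bar y)|\le C\gep r^{-1/4}\big(1+|u|+e^{-u/4}\big).
\end{equation}
Since $v\ge y_0+S$, replacing $F(\bar y+u)$ by $F(\bar y)$ changes $J$ by $O(\gep^2r^{-1/4}Y)$. Let $k_0=\int k$. The integral in $u$ is then explicit:
\[
\int e^{-\alpha(u+v)}\Lambda(e^u,e^{u+v})\dd u=k_0\big(j(v)-\ind_{v<0}\big),\qquad j(v):=\frac{(1+e^v)^\alpha-1-\alpha e^v}{e^{\alpha v}}-\ind_{v\ge0}.
\]
We have $\int j=\gamma_\alpha/2$ by \eqref{gamma}, and both $|j(v)|$ and $k(v)$ are $O(\min(e^{v/3},e^{-(\alpha-1)v}))$. Using \eqref{reg} at $\bar y=0$, and $\bE S=0$, we obtain
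\[
\bE\int F(v-S)\big(j(v)-\ind_{v<0}\big)\dd v=\tfrac12\gamma_\alpha F(0)-N+O(\gep r^{-1/4}).
\]
By \eqref{reg} again, $k_0F(\bar y)=\int F(\bar y+u)k(u)\dd u+O(\gep r^{-1/4})$. As $N\le C\gep\log r$, each of the two terms equals $(\frac12\gamma_\alpha F(0)-N)\int FD+O(\gep^2r^{-1/4}YM+\cE)$. This proves \eqref{second}.\qed

\section{A comparison principle}\label{sec:comp}

We now let the profile depend on $\ell$. The derivative of $\lambda$ at fixed $w$ corresponds to the operator
\[
\cT:=\partial_\ell-\partial_y-\delta .
\]
Two modifications of the profile are needed. First, small atoms must be discarded as $\ell$ grows, to keep $\kappa\tau$ small. We discard them in a way that preserves their total variance. For this, fix a smooth function $\chi\ge0$, depending continuously on $\alpha$, such that
\begin{equation}\label{chi}
\chi=0\text{ on }(-\infty,-1],\qquad\chi=1\text{ on }[0,\infty),\qquad\int\chi'(u)e^{(2-\alpha)u}\dd u=0 .
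\end{equation}
A smooth step plus a suitable positive bump has these properties. Second, we add a boundary layer, whose transport absorbs the errors involving $M_0$.

Let $x_0\in[-\infty,0]$ be the logarithm of the truncation level, and set
\[
y_0:=\max(x_0-\ell,-\log r-1).
\]
We call $\ell$ \emph{early} if $y_0>-\log r-1$, and \emph{late} otherwise. Let $\varsigma(\ell)$ satisfy
\begin{equation}\label{sig}
r^{-5/4}\le\varsigma\le r^{-1/4},\qquad|\varsigma'|\le\varsigma/(2Y),\qquad\varsigma=r^{-1/4}\text{ for early }\ell .
\end{equation}
To a Lipschitz function $G(\ell,y)$ we associate the profiles
\[
F^\pm:=G\,\Omega^\pm\,\ind_{[y_0,3r]},\qquad\Omega^\pm:=\big(1\pm\varsigma e^{-y/Y}\big)\chi(y+\log r).
\]
We assume that, for some $\gep=\gep(\ell)\le C_0r^{-2}$ and all $y\in[y_0,3r]$,
\begin{equation}\label{hyp}
\gep/C_0\le G\le\gep,\qquad|\partial_yG|\le C_0\gep/r,\qquad|\cT G|\le C_0 .
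\end{equation}
Finally we put $e(\ell):=\gep^2\big(r^{-1/5}+e^{-(\alpha-1)y_0}\ind_{\{\ell\text{ early}\}}\big)$ and
\[
\cN[G](y):=\begin{cases}\bE\big[(G\ind_{[y_0,3r]})^{*2}(y-S)\big]&\text{if }y_0>0,\\[2pt] \int_0^yG(u)G(y-u)\,\dd u+\gamma_\alpha G(0)G(y)&\text{if }y_0\le0 .\end{cases}
\]

\begin{proposition}\label{prop:comp}
There is a constant $C_1$ such that the following holds for $r\ge r_0$.
\begin{itemize}
\item[(i)] If $\cT G-\cN[G]\ge C_1e(\ell)$ on $[y_0,2r]$, then $\frac{\dd}{\dd\ell}\cF\le CKr^{-2}$ along $F^+$.
\item[(ii)] If $\cT G-\cN[G]\le-C_1e(\ell)$ on $[y_0,2r]$, then $\frac{\dd}{\dd\ell}\cF\ge-CKr^{-7/2}$ along $F^-$.
\end{itemize}
\end{proposition}

We call $G$ a \emph{supersolution} in case (i) and a \emph{subsolution} in case (ii). Since $\cF$ is non-increasing in $\lambda$, a supersolution may also jump upwards, and a subsolution downwards.

\begin{proof}
Write $F=F^\pm$ and $\Omega=\Omega^\pm$. After a change of constants, $F$ is admissible, and it is regular for late $\ell$. We first show that
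\begin{equation}\label{PN}
\cP=\int_{y_0}^{2r}\Omega\,\cN[G]\,D\,\dd y+O\big(e(\ell)M+\cE\big).
\end{equation}
The factor $1\pm\varsigma e^{-y/Y}$ changes $F*F$ by $O(\gep^2\varsigma Y)$. Since $|\cN[G]|\le C\gep^2(1+|y|)$, we have $(\Omega-1)\cN[G]=O(\gep^2\varsigma Y)$ for $y\ge0$. For $y\le Y$ all the integrands involved are $O(\gep^2Y)$, which contributes $O(\cE)$.

For early $\ell$, \eqref{PN} now follows from \eqref{first}. Indeed, when $y_0\le0$, the functions $\bE[F*F(y-S)]$ and $\cN[G]$ differ by $O(\gep^2(1+|y_0|))=O(e(\ell))$. For late $\ell$ and $0\le y\le\frac52r$,
\[
F*F(y)=\int_0^yG(u)G(y-u)\,\dd u+2NG(y)+O(\gep^2r^{-1/4}Y).
\]
The integral has second derivative $O(\gep^2/r)$, and $NG$ has derivative $O(\gep^2Y/r)$. As $\bE S=0$, the same expression approximates $\bE[F*F(y-S)]$ on $[Y,2r]$. The terms containing $N$ then cancel in \eqref{second}, and \eqref{PN} follows.

The edge at $\log w=x_0$ does not move, and the edge at $y=3r$ contributes $O(Ke^{-cr})$ by \eqref{Dlarge}. Therefore
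\[
\frac{\dd\cF}{\dd\ell}=\cB-\int_{y_0}^{2r}\Omega\,\big(\cT G-\cN[G]\big)D-\int_{y_0}^{2r}G\,(\partial_\ell-\partial_y)\Omega\;D+O\big(e(\ell)M+\cE\big).
\]
By \eqref{Dlarge} and \eqref{Dsmall}, $\int_{y_0}^{2r}\Omega D\ge M/4-CKe^{-cr}$. So the first integral has the required sign and absorbs $O(e(\ell)M)$ if $C_1$ is large. For the second integral we compute
\[
(\partial_\ell-\partial_y)\Omega=\pm\varsigma e^{-y/Y}\chi\Big(\frac1Y+\frac{\varsigma'}\varsigma+\frac{yY'}{Y^2}\Big)-\Big(1+\frac1r\Big)\big(1\pm\varsigma e^{-y/Y}\big)\chi' .
\]
The first parenthesis is at least $1/(3Y)$. Thus the first term gives a gain of the required sign, of size at least $c\,\gep\varsigma Y^{-1}M_0-CKe^{-cr}$. This gain dominates the part $\gep^2YM_0$ of $\cE$.

It remains to treat the term containing $\chi'$, which is present only if $y_0\le-\log r$. By \eqref{Dsmall} and \eqref{MM} it is $O(\gep r^{-1/3}M_0)$. This is negligible for early $\ell$, where $\varsigma=r^{-1/4}$. For late $\ell$, the function $G(1\pm\varsigma e^{-y/Y})De^{-(2-\alpha)y}$ is constant on the support of $\chi'(\cdot+\log r)$, up to a relative error $O(r^{-1}+\varsigma/Y)$. By \eqref{chi} the term is then
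\[
O\big(\gep r^{-1/3}(r^{-1}+\varsigma/Y)M_0\big)=o(\gep\varsigma Y^{-1}M_0).
\]
We conclude using $0\le\cB\le CKr^{-2}$.
\end{proof}

\begin{cor}\label{cor:shift}
Suppose that $G$ solves
\begin{equation}\label{flow}
\cT G(y)=\int_0^yG(u)G(y-u)\,\dd u+\gamma_\alpha G(0)G(y),
\end{equation}
and satisfies \eqref{hyp} and $\partial_\ell G\ge\gep^2r/C_0$ for $y\in[-2\log r,4r]$. Then, for late $\ell\le-r_0$, the function $G(\ell+r^{-1/6},y)$ is a supersolution and $G(\ell-r^{-1/6},y)$ is a subsolution.
\end{cor}
\begin{proof}
The equation is autonomous, so the defect equals $\pm\frac16r^{-7/6}\partial_\ell G$. Its size is at least $c\,\gep^2r^{-1/6}$, which exceeds $C_1\gep^2r^{-1/5}$ for large $r$.
\end{proof}

\section{The two kinds of critical sequences}\label{sec:seq}

\subsection{The limiting trajectory}
As in \cite{DR,HMP}, we look for exponential solutions. The function $\sa e^{by}$ solves \eqref{flow} if $b'=\sa$ and $\sa'=\sa(\delta+b+\gamma_\alpha\sa)$. We use the orbit
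\[
\sa=\sa_\delta(b):=\int_0^be^{\gamma_\alpha(b-u)}(\delta+u)\,\dd u\asymp b(b+\delta),\qquad0<b\le1 .
\]
Expanding the exponential gives
\[
\frac1{\sa_\delta(b)}=\frac2{b(b+2\delta)}-\frac{2\gamma_\alpha}3\,\frac{b+3\delta}{(b+2\delta)^2}+O(1).
\]
Hence $1/\sa_\delta$ has a primitive $\sT_\delta$ with
\begin{equation}\label{T}
\begin{aligned}
\sT_\delta(b)&=\frac1\delta\log\frac b{b+2\delta}-\frac{2\gamma_\alpha}3\Big(\log(b+2\delta)-\frac\delta{b+2\delta}\Big)+O(b),\\
\sT_0(b)&=-\frac2b-\frac{2\gamma}3\log b+O(b),
\end{aligned}
\end{equation}
and $\sT_\delta\to\sT_0$ locally uniformly on $(0,1]$ as $\delta\to0$. Define
\[
G_{\delta,\theta}(\ell,y):=\sa_\delta(b)e^{by},\qquad\text{where }\sT_\delta(b)=\ell+\theta,
\]
and
\[
H^\pm_{r,\theta}(y):=G_{0,\theta}\big(-r\pm r^{-1/6},y\big)\big(1\pm r^{-5/4}e^{-y/Y}\big)\chi(y+\log r)\ind_{\{y\le3r\}}.
\]
Let $\cF_r(H)$ be the free energy of the profile $H$ at scale $-r$, with $\alpha=p$. Along a critical sequence, let $Z^n(\phi)$ be the averaged partition function without cutoff, and let $\cF^n=\E\log(1+Z^n(\phi))$.

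\begin{proposition}\label{prop:sand}
For every $\theta$-critical sequence there are $C$ and $r_0$ such that, for $r\ge r_0$ and $K\le1$,
\begin{equation}\label{sand}
\cF_r(H^+_{r,\theta})-CKr^{-1}\le\liminf_n\cF^n\le\limsup_n\cF^n\le\cF_r(H^-_{r,\theta})+CKr^{-5/2}.
\end{equation}
In case \textup{(II)}, $C$ and $r_0$ can be chosen uniformly in $\theta\le0$.
\end{proposition}

In both cases we construct a supersolution and a subsolution that start from the given model, and whose profiles at scale $-r$ converge to $H^\pm_{r,\theta}$ as $n\to\infty$. Then \eqref{sand} follows by integrating Proposition~\ref{prop:comp}, since $\cF$ is continuous in $(\tau,\lambda)$ by Lemma~\ref{lem:diff}.

\subsection{Proof of Proposition \ref{prop:sand} in case (II)}
Take $x_0=-\infty$ and $\varsigma=r^{-5/4}$. By \eqref{T},
\[
\lim_{\ell\to-\infty}e^{-\delta\ell}G_{\delta,\theta'}(\ell,0)=2\delta^2\exp\Big(\delta\big(\theta'+\tfrac{2\gamma_\alpha}3(\log2\delta-\tfrac12)\big)\Big).
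\]
Choose $\theta'$ so that this limit equals $\alpha\beta^\alpha/A_\alpha$. Since $A_\alpha$ and $\gamma_\alpha$ are smooth in $\alpha$, there is a constant $\theta_2$ for which \eqref{winII} means exactly that $\theta'\to\theta$.

We check the assumptions of Corollary~\ref{cor:shift} for $G=G_{\delta,\theta'}$, uniformly for $\theta'$ bounded above. For large $r$, either $b+2\delta\le1/r$, or \eqref{T} gives $b\le2\delta/(e^{\delta r/4}-1)$. In both cases $b\le C/r$ and $\sa\le Cr^{-2}$. So \eqref{hyp} holds with $\gep=C\sa$, and
\[
\partial_\ell G=\sa\,(\delta+b+\gamma_\alpha\sa+\sa y)\,e^{by}\ge c\,\sa(\delta+b)\ge c'\sa^2r .
\]
The profiles at scale $-r$ converge to $H^\pm_{r,\theta}$ because $\sT_\delta\to\sT_0$.

It remains to see that, for fixed $n$, the free energies along $F^\pm$ tend to $\cF^n$ as $\ell\to-\infty$. In this limit $\tau\to0$. The density of $\lambda$ with respect to $\alpha\beta^\alpha w^{-1-\alpha}\dd w$ stays bounded and tends to $1$ pointwise. The truncated noises that define $\cZ^n$ have the same properties. So it suffices to show that these properties determine $\lim\cF$.

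By Lemma~\ref{lem:diff} and \eqref{lip} we may assume, up to a uniformly small error, that $\lambda$ vanishes above some $R$ and that $\phi$ vanishes for $t>R$. Realize all the noises by thinning one Poisson process, and fix $\alpha'\in(\alpha,p)$. For predictable $g$, the Burkholder--Davis--Gundy inequality gives
\[
\E\Big|\int g\,\dd\xi\Big|^{\alpha'}\le C\int w^{\alpha'}\lambda(\dd w)\int\E|g|^{\alpha'}\dd z .
\]
We iterate it, as in \cite{BCL,Go}. The $k$-th term of \eqref{chaos} then has moment of order $\alpha'$ at most $C^k\|f\|_\infty^{\alpha'}/\Gamma(1+k\nu)$, where $\nu=1-\frac d2(\alpha'-1)>0$. The same inequality, applied to differences, shows that each term converges in $L^{\alpha'}$ to the iterated integral without cutoff against the limiting noise. This proves the claim.\qed

\subsection{Proof of Proposition \ref{prop:sand} in case (I)}
Here $\delta=0$. Put $g:=\beta^p/c_d\asymp L^{-2}$ and $x_0:=\log(\beta a)=-L+O(\log L)$. At any scale $\ell$, the L\'evy measure of the model has profile $g\ind_{\{y\ge x_0-\ell\}}$.

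\emph{Step 1: introducing the cutoff.} At $\ell_0:=-4L$ we have $\tau\le Ce^{-4(p-1)L}$, while $\kappa\le Ce^{(p-1)L}$. By Lemma~\ref{lem:diff}, introducing this cutoff changes $\cF$ by at most $C(\kappa+\kappa^2)\tau=o(1)$. Changing the profile by a bounded amount on $\{w>e^L\}$ also changes $\cF$ by $o(1)$.

\emph{Step 2: an approximate solution $G$.} For $\ell_0\le\ell<x_0$ we have $y_0=x_0-\ell>0$. Set
\[
f_1=g\ind_{\{y\ge y_0\}},\qquad f_k=g^k\frac{(y-ky_0)_+^{2k-2}}{(2k-2)!},\qquad G=\sum_{k\ge1}f_k+\big(\bE f_2(y-S)-f_2(y)\big).
\]
The last bracket and its $y$-derivative are $O(g^2)$. We have $\cT f_k=\sum_{i+j=k}f_i*f_j$, and hence
\[
\cT G=\bE[f_1*f_1(y-S)]+\sum_{i+j\ge3}f_i*f_j .
\]
The last sum has second derivative $O(L^{-5}e^{\sqrt g|y|})$. As $\bE S=0$, it follows that $\cT G-\cN[G]=O(L^{-5})$ on $[y_0,2r]$.

As $\ell\uparrow x_0$, the function $G$ tends to $g\cosh(\sqrt g\,y)+O(g^2)$. For $\ell\ge x_0$ we let $G$ be the exact solution of \eqref{flow} started from $g\cosh(\sqrt g\,y)$. It equals $a_1e^{b_1y}+a_2e^{b_2y}$, where for $\{i,j\}=\{1,2\}$
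\begin{equation}\label{ode}
b_i'=a_i,\qquad a_i'=a_i\Big(b_i+\frac{2a_j}{b_i-b_j}+\gamma(a_1+a_2)\Big),
\end{equation}
with $a_1=a_2=g/2$ and $b_1=-b_2=\sqrt g$ at $\ell=x_0$. We prove the following lemma in the appendix.

\begin{lemma}\label{lem:ode}
For small $g$, the solution of \eqref{ode} exists until $b_1=1$. With $u=b_1/\sqrt g$, it satisfies
\[
a_1=\sa_0(b_1)+O(g),\quad a_1\asymp b_1^2,\quad0<a_2\le Cgu^{-2},\quad|b_2|\le C\sqrt g,\quad b_1-b_2\ge cb_1 .
\]
Moreover there is a constant $I$, depending only on $d$, such that as $g\to0$, uniformly in $u$,
\[
\ell=\sT_0(b_1)+x_0+\frac\mu{\sqrt g}+\frac\gamma3\log g+I+O\big(g^{-1/2}u^{-3}\big)+o(1).
\]
\end{lemma}

Since $x_0=-L+\frac1p\log(c_dg)$, there is a constant $\theta_1$ for which \eqref{winI} means that
\[
x_0+\frac\mu{\sqrt g}+\frac\gamma3\log g+I\longrightarrow-\theta .
\]
By the lemma, $G$ then converges to $G_{0,\theta}$ locally uniformly on $(-\infty,-r_0]\times\R$.

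Fix a large constant $u_0$. For $u\ge u_0$ and $r\ge r_0$, the lemma and \eqref{T} give $b_1\asymp1/r$. Furthermore $a_1'\ge cb_1^3$, whereas $|a_2'|+a_2^2r\le Cb_1^3u^{-4}$. So in this range $G\asymp r^{-2}$ and $\partial_\ell G\ge cr^{-3}$, and Corollary~\ref{cor:shift} applies. Let $\ell_1$ be the scale at which $u=2u_0$. Both $-\ell_1$ and $\ell_1-x_0$ are of order $L$. On $[\ell_0,\ell_1]$, condition \eqref{hyp} holds with $\gep=CL^{-2}$.

\emph{Step 3: the supersolution and the subsolution.} Choose $\varsigma$ as in \eqref{sig}, with $\varsigma=r^{-5/4}$ for $\ell\ge\ell_1$. This is possible because $\ell_1-x_0\gg Y\log L$. On $[\ell_0,\ell_1]$ we use $G\pm\zeta(\ell)$. Here $\zeta$ starts from $C_2g^2$, jumps by $C_2g^2$ at $\ell=x_0$, and otherwise solves
\[
\zeta'=C_2\big(\zeta/L+e(\ell)\big).
\]
We have $\int_{\ell_0}^{\ell_1}e(\ell)\dd\ell\le CL^{-4}(L^{4/5}+L^{2/3})$, and therefore $\zeta=O(L^{-16/5})$. Since $|\cN[G\pm\zeta]-\cN[G]|\le C\zeta/L$, the functions $G\pm\zeta$ are a supersolution and a subsolution if $C_2$ is large. At $\ell_0$ their profiles lie above and below $g\ind_{\{y\ge y_0\}}$ on $\{w\le e^L\}$, as required by Step 1.

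At $\ell_1$ we switch to $G(\ell\pm r^{-1/6},y)$. These functions differ from $G$ by at least $cL^{-19/6}\gg\zeta$, so the jumps have the permitted signs. At scale $-r$ the profiles converge to $H^\pm_{r,\theta}$.\qed

\section{Convergence and properties of the limit: proof of Theorems \ref{thm:main} and \ref{thm:prop}}\label{sec:proof}

Diffusive scaling by $\mathsf D_c$ replaces $a$ by $ac^{-d}$ in case (I), and $\beta^\alpha$ by $\beta^\alpha c^{d\delta}$ in case (II). It therefore turns a $\theta$-critical sequence into a $(\theta+d\log c)$-critical one. We write $\cG_t$ for the $\sigma$-field of the noise up to time $t$.

\subsection{Convergence of the averaged partition functions}
Take two $\theta$-critical sequences, with free energies $\cF^n$ and $\tilde\cF^n$. Let $c>1$ and $\eta=d\log c$. The rescaled first sequence has free energy $\cF^n(\phi_c)$, where $\phi_c(s,t,B)=c^{-4}\phi(s/c^2,t/c^2,\mathsf D_cB)$.

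For fixed $\theta$, the derivative $\partial_\ell\log G_{0,\theta}$ is at least a constant times $1/r$ on $[-2\log r,4r]$. Since $r^{-5/4}\ll\eta/r$, we have $H^+_{r,\theta}\le H^-_{r,\theta+\eta}$ for large $r$. Proposition~\ref{prop:sand} and monotonicity give
\[
\limsup_n\cF^n(\phi_c)\le\cF_r(H^-_{r,\theta+\eta})+Cr^{-5/2}\le\cF_r(H^+_{r,\theta})+Cr^{-5/2}\le\liminf_n\tilde\cF^n(\phi)+Cr^{-1}.
\]
Let $r\to\infty$ and then $c\downarrow1$. As $\|\phi_c-\phi\|_1\to0$, \eqref{lip} yields $\limsup\cF^n(\phi)\le\liminf\tilde\cF^n(\phi)$. So $\cF^n(\phi)$ converges, and its limit $\cF^\theta(\phi)$ depends only on $\theta$ and $\phi$. By \eqref{lip} this extends to all $\phi\in L^1_+(\oQ)$.

The variables $Z^n(\phi)$ have bounded mean. The law of an integrable $X\ge0$ is determined by $K\mapsto\E\log(1+KX)$, whose derivative gives the Stieltjes transform of $X$. Hence $Z^n(\phi)$ converges in law to a variable $Z^\theta(\phi)$ whose law depends only on $\theta$ and $\phi$.

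\subsection{Uniform integrability and short times}
Divide the lower bound in \eqref{sand} by $K$ and let $K\to0$. This gives $\E Z^\theta(\phi)\ge\oQ(\phi)-C/r$ for all large $r$. So no mass is lost, and $(Z^n(\phi))_n$ is uniformly integrable. By \eqref{lip} this holds for all $\phi\in L^1_+(\oQ)$. Now take $\phi_T=\ind_{\{-1<s<0,\ T<t<T+1\}}$. Then
\begin{equation}\label{cond}
\cZ^n_{0,T}(1)=\E\big[Z^n(\phi_T)\,\big|\,\cG_T\big].
\end{equation}
Therefore $\cZ^n_{0,T}(1)$ and its conditional expectations $\cZ^n_{s,T}(1)$ are uniformly integrable.

As $\theta\to-\infty$ with $r$ fixed, $H^+_{r,\theta}\to0$. By the uniformity in Proposition~\ref{prop:sand} and Jensen's inequality, $\cF^\theta(\phi)\to\log(1+\oQ(\phi))$. This holds first for test functions and then for all $\phi\in L^1_+(\oQ)$. By strict concavity, $\E|Z^\theta(\phi)-\oQ(\phi)|\to0$. Put $\Delta_n(t):=\E|\cZ^n_{0,t}(1)-1|$, which is non-decreasing in $t$. By \eqref{cond} and scaling,
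\begin{equation}\label{short}
\lim_{t\to0}\limsup_n\Delta_n(t)=0 .
\end{equation}

\subsection{Fixed times}
Let $f\ge0$ be a bounded function of $(B_v)_{v\in[s,t]}$. The Markov property at time $t$ gives
\begin{equation}\label{markov}
\E|\cZ^n_{s,t+\eta}(f)-\cZ^n_{s,t}(f)|\le\|f\|_\infty\Delta_n(\eta).
\end{equation}
For $0<\eta<s$ and $t'\ge t$, we use the Markov property at time $s$ and reverse time on $[s-\eta,s]$. This gives
\[
\E|\cZ^n_{s-\eta,t'}(f)-\cZ^n_{s,t'}(f)|\le\|f\|_\infty\Big(\Delta_n(\eta)+2\iint|\rho_{s-\eta}(x')-\rho_s(x)|\,\rho_\eta(x-x')\,\dd x\,\dd x'\Big).
\]
In case (II) both bounds are obtained for $a>0$ and pass to the limit in $L^1$. Let
\[
\phi^\eta(s',t',B):=\eta^{-2}\ind_{\{s-\eta<s'<s,\ t<t'<t+\eta\}}f(B).
\]
By \eqref{short}, $\limsup_n\E|Z^n(\phi^\eta)-\cZ^n_{s,t}(f)|\to0$ as $\eta\to0$. When $s=0$, only \eqref{markov} is needed. It follows that every sum $\sum_i\cZ^n_{s_i,t_i}(f_i)$ with bounded $f_i\ge0$ converges in law, to a limit that depends only on $\theta$.

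The random measures $\cZ^n_{s,t}$ are tight, since their mean does not depend on $n$, and we have just shown that their joint Laplace functionals converge. This proves the convergence in Theorem~\ref{thm:main}. Items (i) and (iii) of Theorem~\ref{thm:prop}, and the first part of (iv), pass to the limit.

\subsection{Almost sure positivity}
For $v\in\R^d$ consider the bounded function
\[
f_v=e^{v\cdot B_T-|v|^2T/2}\,\ind_{\{\sup_{t\le T}|B_t-vt|\le1\}},\qquad X_v:=\cZ^n_{0,T}(f_v),\qquad c_0:=\bQ(f_0)>0 .
\]
The noise is invariant under $(t,x)\mapsto(t,x+vt)$. By the Cameron--Martin formula, the law of $\E[X_v\wedge R\,|\,\cG_s]$ therefore does not depend on $v$. Moreover
\[
\E\big|\E[X_0\,|\,\cG_s]-c_0\big|\le\Delta_n(s)+\bQ\Big(\big|\bQ[f_0\,|\,(B_t)_{t\le s}]-c_0\big|\Big).
\]
Fix $\eta>0$. By \eqref{short} and uniform integrability, we can choose $s$ and $R$ such that, for large $n$,
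\[
\bbP\big(\E[X_v\wedge R\,|\,\cG_s]<c_0/2\big)\le\eta .
\]
Outside this event, $\bbP(X_v\ge c_0/4\,|\,\cG_s)\ge c_0/(4R)$.

Choose $v_1,\dots,v_{2j}$ at mutual distances larger than $2/s$. The corresponding tubes are disjoint after time $s$, so the $X_{v_i}$ are independent given $\cG_s$. With probability at least $1-2\eta$, at least $j$ of them satisfy the conditional bound above. Hence, for large $n$,
\[
\bbP\Big(\cZ^n_{0,T}(1)<\frac{c_0}{4\max_i\|f_{v_i}\|_\infty}\Big)\le2\eta+\Big(1-\frac{c_0}{4R}\Big)^j .
\]
Letting $n\to\infty$, then $j\to\infty$, then $\eta\to0$, we get $\bbP(\sZ^\theta_{0,T}(1)=0)=0$. This completes the proof of Theorem~\ref{thm:main}.\qed

\subsection{The limit is disordered}
Take $\phi=e^{-|s|-t}$. The L\'evy measure with profile $H^-_{r,\theta}$ dominates $cr^{-2}\ind_{[1,2]}(w)\dd w$. Consider $\lambda=v\ind_{[1,2]}(w)\dd w$ with $v\le cr^{-2}$. The term $\sigma=\emptyset$ in \eqref{sum} bounds $Z[z]$ below by a positive constant on $[1,2]\times[0,1]^d$. Also $Z\le2\oQ(\phi)$ with probability at least $1/2$. So \eqref{dlambda} shows that $-\partial_v\cF$ is bounded below by a positive constant. By \eqref{sand},
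\[
\cF^\theta(\phi)\le\log(1+\oQ(\phi))-c'r^{-2}+Cr^{-5/2}<\log(1+\oQ(\phi))
\]
for large $r$. Thus $Z^\theta(\phi)$ is not constant.

Suppose that $\Delta_n(T)\to0$ for some $T>0$. By \eqref{markov}, $\Delta_n$ is subadditive, so $\Delta_n(t)\to0$ for all $t$. Since $\E|\cZ^n_{s,t}(1)-1|\le\Delta_n(t)$, the variable $Z^\theta(\phi)$ would be constant, a contradiction. Hence $\sZ^\theta_{0,T}(1)$ is not deterministic.

Suppose next that $\bQ^\theta_T$ is deterministic. By (i) it then equals $\bQ$. Fix $s\in(0,T)$, and let $U_\pm$ be the event that the first coordinate of $\pm B$ is positive on $[s,T]$. Put $X_\pm=\cZ^n_{0,T}(\ind_{U_\pm})$. By uniform integrability,
\[
\E\big|X_\pm-\bQ(U_+)\cZ^n_{0,T}(1)\big|\to0 .
\]
Given $\cG_s$, the variables $X_+$ and $X_-$ are independent. Thus $\E|X_+-\E[X_-|\cG_s]|\le\E|X_+-X_-|\to0$. It follows that $\E|\cZ^n_{0,T}(1)-\cZ^n_{0,s}(1)|\to0$ for every $s\in(0,T)$. By \eqref{short} this gives $\Delta_n(T)\to0$, which we have excluded. This proves (ii).

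Finally, suppose that $\sZ^\theta$ and $\sZ^{\theta'}$ have the same law, with $\theta'<\theta$. By (iii), $\sZ^\theta_{0,1}(1)$ has the law of $\sZ^{\theta-j(\theta-\theta')}_{0,1}(1)$ for every $j\ge1$. The latter tends to $1$, which contradicts (ii). This completes the proof of Theorem~\ref{thm:prop}.\qed

\appendix

\section{The two-exponential solution: proof of Lemma \ref{lem:ode}}

Write $b_1=\sqrt g\,u$, $b_2=\sqrt g\,v$, $a_1=gP$, $a_2=gQ$ and $\eta=\gamma\sqrt g$. We use $u\ge1$ as the variable, so that $\dd\ell=\dd u/(\sqrt gP)$. At $u=1$ we have $P=Q=\frac12$ and $v=-1$. Let
\[
P_\eta(u):=\int_0^ue^{\eta(u-x)}x\,\dd x=\sa_0(b_1)/g,
\]
and introduce the coordinates
\[
X_1=e^{-\eta u}(P-P_\eta),\qquad X_2=v,\qquad X_3=\log\big(Q(u-v)^2\big)-\eta u .
\]
Then \eqref{ode} becomes
\begin{equation}\label{X}
X_1'=e^{-\eta u}Q\Big(\frac2{u-v}+\eta\Big),\qquad X_2'=\frac QP,\qquad X_3'=\frac vP+\frac QP\Big(\eta-\frac2{u-v}\Big).
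\end{equation}

\emph{The case $\eta=0$.} As long as $u>v$, we have $X_1\ge0$, that is $P\ge u^2/2$. Also $v\ge-1$ and
\[
\Big(\log\frac QP\Big)'=\frac{v-u}P-\frac{2(1+Q/P)}{u-v}\le-\frac2{u+1}.
\]
Hence $Q/P\le4/(u+1)^2$, which gives $v\le1$ and $u-v\ge2$. So the solution exists for all $u\ge1$. By \eqref{X}, first $X_3$ and then $X_1$ is bounded.

\emph{Perturbation in $\eta$.} Let $|\eta|\le|\gamma|\sqrt g$ and $u\le1/\sqrt g$, with $g$ small. In a fixed small neighbourhood of the previous trajectory we have $P\asymp u^2$, $u-v\asymp u$ and $Q\asymp u^{-2}$. There, the vector field \eqref{X} and its $X$-derivative are $O(u^{-2})$, and its $\eta$-derivative is $O(u^{-1})$. Gronwall's lemma gives $|\partial_\eta X|\le C(1+\log u)$. Since $\sqrt g\log g\to0$, the solution stays in the neighbourhood up to $u=1/\sqrt g$. This proves the bounds of the lemma.

The function $\Phi(u,\eta):=1/P-1/P_\eta=-e^{\eta u}X_1/(PP_\eta)$ satisfies $\Phi=O(u^{-4})$ and $\partial_\eta\Phi=O(u^{-3})$. By dominated convergence,
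\[
\int_1^{1/\sqrt g}\Phi(u,\gamma\sqrt g)\,\dd u=I_0+I\sqrt g+o(\sqrt g),
\]
where $I_0=\int_1^\infty\Phi(u,0)\,\dd u$ and $I=\gamma\int_1^\infty\partial_\eta\Phi(u,0)\,\dd u$. Now
\[
\ell-x_0=\sT_0(b_1)-\sT_0(\sqrt g)+g^{-1/2}\int_1^u\Phi .
\]
Together with \eqref{T}, this gives the formula of the lemma with $2+I_0$ in place of $\mu$.

\emph{The value of the constant.} The number $2+I_0$ equals $\int_1^\infty\dd u/P$ at $\eta=0$. It is therefore the explosion time of \eqref{ode} when $\gamma=0$, $g=1$ and $x_0=0$. In that case $\Sigma=b_1+b_2$ and $\Psi=b_1b_2$ satisfy
\[
\Sigma''=\Sigma\Sigma'-\Psi',\qquad\Psi''=\Sigma'\Psi,\qquad(\Sigma,\Sigma',\Psi,\Psi')(0)=(0,1,-1,0).
\]
Let $W_\pm(\ell)=\cosh\frac\ell2\cos\frac\ell2\pm\sinh\frac\ell2\sin\frac\ell2$. These functions satisfy $W_\pm''=\pm\frac12W_\mp$ and $4W_+'W_-'=W_-^2-W_+^2$. From these identities one checks that the solution is
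\[
\Sigma=-2W_-'/W_-,\qquad\Psi=-W_+/W_- .
\]
The explosion time is thus the first positive zero of $W_-$. Since $W_+>0$ on $[0,\pi]$ and $2W_+W_-=1+\cos\ell\cosh\ell$, this zero is $\mu$.\qed

\end{document}
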